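\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{The Planar Navier-Stokes-Maxwell System in the Energy Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35Q35; Secondary: 35Q61, 76W05, 82D10}

\begin{abstract}
The Navier-Stokes-Maxwell system with Ohm's law is the viscous fluid limit of the two-species Vlasov-Maxwell-Boltzmann system. In two space dimensions we prove that it has a unique global Leray solution for every initial state of finite energy, with Lipschitz dependence on the data. We assume no smallness and no additional regularity of the electromagnetic field.
\end{abstract}

\maketitle

\section{The Vlasov-Maxwell-Boltzmann System and its Fluid Limits}

The densities $F_\pm(t,x,v)$ of a dilute plasma with two species obey the Vlasov-Maxwell-Boltzmann system. It consists of the kinetic equations
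\[
\partial_tF_\pm+v\cdot\nabla_xF_\pm\pm(E+v\times B)\cdot\nabla_vF_\pm=Q(F_\pm,F_\pm)+Q(F_\pm,F_\mp)
\]
and Maxwell's equations for the field $[E,B]$. When collisions are frequent, the fluctuations of $F_\pm$ about a Maxwellian are described by a velocity $u$, a charge density $n$ and a current $j$. These solve the Navier-Stokes-Maxwell system
\begin{equation}\label{nsm}
\begin{aligned}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p&=nE+j\times B,&\nabla\cdot u&=0,\\
\partial_tE-\nabla\times B&=-j,\\
\partial_tB+\nabla\times E&=0,&\nabla\cdot B&=0,
\end{aligned}
\end{equation}
together with Ohm's law
\begin{equation}\label{ohm}
j=nu+J,\qquad J=E+u\times B-\nabla\varphi .
\end{equation}
We treat three closures of \eqref{ohm}:
\[
{\rm (I)}\ \ n=\varphi=0;\qquad
{\rm (II)}\ \ n=\nabla\cdot E=\nabla\cdot J=0;\qquad
{\rm (III)}\ \ n=\varphi=\nabla\cdot E .
\]
In (II) the potential $\varphi$ is a Lagrange multiplier. The kinetic model leads to (III) when collisions between the two species are strong, and to (II) when they are weak \cite{ASR}. It also gives a heat equation for the temperature, which does not act on \eqref{nsm} and which we omit. The closure (I) is the one most studied in fluid mechanics. We have set the physical constants equal to one. Other values change only the coefficients in our multipliers.

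Global classical solutions of the kinetic system near Maxwellians are due to Guo \cite{Guo} in the periodic box and to Strain \cite{Strain} in the whole space. For small smooth perturbations the limit to (III) was justified by Jiang and Luo \cite{JL}. Formal derivations of Ohm's law were given by Jang and Masmoudi \cite{JM}.

Much less is known when only the physical bounds are available. Ars\'enio and Saint-Raymond \cite{ASR} single out two obstacles to a theory of fluid limits at that level. The first, also recorded in \cite{Strain}, is the construction of renormalized solutions of the kinetic system. The second is that the limiting system itself lacks a Leray theory, so that they can obtain only dissipative solutions in the limit. Both obstacles come from the absence of smoothing in Maxwell's equations. This article concerns the second.

In all three cases smooth solutions satisfy
\begin{equation}\label{energy}
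\frac12\frac d{dt}\int(|u|^2+|E|^2+|B|^2+n^2)\,dx+\int(|\nabla u|^2+|J|^2)\,dx=0 .
\end{equation}
This bound gives no compactness for $J$ or for $B$. Hence it does not let one pass to the limit in the force $J\times B$. The existence of global weak solutions for finite energy data has been an open problem even in two dimensions; see \cite{M,GIM,ASR,AG}.

The known results, mostly for (I), require more of the field. Masmoudi \cite{M} proved global well-posedness in the plane for $u_0\in L^2$ and $E_0,B_0\in H^s$ with $s>0$. Ibrahim and Keraani \cite{IK} and Germain, Ibrahim and Masmoudi \cite{GIM} reached a logarithmic refinement of $L^2$, for small data or for short times. Ars\'enio and Gallagher \cite{AG} obtained planar $H^s$ bounds which are uniform in the speed of light. They also built three-dimensional solutions when the field is small in $H^s$ with $s\ge1/2$.

We solve the planar problem for all three closures, and we obtain uniqueness as well as existence. From now on $x\in\R^2$, vector fields have three components, and $\nabla=(\partial_1,\partial_2,0)$. We do not settle the three-dimensional problem or the kinetic one.

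\section{Notation and Main Results}

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the inner product and norm of $L^2(\R^2)$, and $\|\cdot\|_p$ for the $L^p$ norm. The space $L^q(0,T;L^p)$ is denoted $L^qL^p$. The horizontal part of a vector is $a^h=(a_1,a_2,0)$. The Leray projection ${\bf P}={\bf I}-\nabla\Delta^{-1}\nabla\cdot$ leaves the third component unchanged. Constants $C$ are absolute, and constants $C_R$ depend only on a bound $R$ for the $L^2$ norm of the data.

Let $\Gamma_\tau(y)=(4\pi\tau)^{-1}e^{-|y|^2/4\tau}$ and $H_\tau g=\Gamma_\tau*g$. We set
\[
K_t=\int_0^t\Gamma_\tau\,d\tau,\qquad
k_t=|\nabla K_t|=\int_0^t|\nabla\Gamma_\tau|\,d\tau=\frac{e^{-|y|^2/4t}}{2\pi|y|}.
\]
Then $1+K_t(y)$ is comparable to $1+\log_+(t/|y|^2)$, and
\begin{equation}\label{repr}
g=H_tg-\sum_i\partial_iK_t*\partial_ig .
\end{equation}

Put $U=[u,E,B,n]$. The energy space $\mathcal H$ consists of those $U\in L^2$ with $\nabla\cdot u=\nabla\cdot B=0$ which obey the conditions on $n$ and $E$ in the chosen closure. The energy and the dissipation rate are
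\[
\mathcal E(t)=\tfrac12\|U(t)\|^2,\qquad \mathcal D(t)=\|\nabla u(t)\|^2+\|J(t)\|^2 .
\]
A {\bf Leray solution} on an interval starting at $0$ is a weakly continuous $\mathcal H$-valued function which solves \eqref{nsm} and \eqref{ohm} in distributions and satisfies, for every $t$,
\[
\mathcal E(t)+\int_0^t\mathcal D(t')\,dt'\le\mathcal E(0).
\]
In case (II), Ohm's law means $J={\bf P}(E+u\times B)$. Lemma \ref{basic} below shows that all the products in \eqref{nsm} are defined.

\begin{theorem}\label{main}
Fix one of the closures {\rm (I)}, {\rm (II)}, {\rm (III)}. For every $U_0\in\mathcal H$ there is exactly one global Leray solution with $U(0)=U_0$. It belongs to $C([0,\infty);\mathcal H)$ and satisfies
\[
\mathcal E(t)+\int_0^t\mathcal D(t')\,dt'=\mathcal E(0).
\]
If $U$ and $\bar U$ are two solutions with $\|U_0\|,\|\bar U_0\|\le R$, then
\begin{equation}\label{lip}
\|U(t)-\bar U(t)\|^2+\int_0^t\big\{\|\nabla(u-\bar u)\|^2+\|J-\bar J\|^2\big\}\,dt'\le C_Re^{C_Rt}\|U_0-\bar U_0\|^2 .
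\end{equation}
\end{theorem}

Applying \eqref{lip} to translates shows that $H^s$ regularity persists for $0<s\le1$, with growth constants that depend only on the energy.

The arguments of \cite{M,AG} bound $u$ in $L^2L^\infty$, which costs a logarithm of a higher norm of the field. We do not estimate that norm. We show instead that $u$ and $J$ are under control wherever an electromagnetic wave can be.

By a {\bf wave} on $[0,T]$ we mean a solution $G=[E_G,B_G]\in C([0,T];L^2)$ of
\[
\partial_tE_G-\nabla\times B_G=-j_G,\qquad \partial_tB_G+\nabla\times E_G=0,\qquad\nabla\cdot B_G=0,
\]
with $j_G\in L^1L^2$. We put $\|G\|_X=\|G(0)\|+\|j_G\|_{L^1L^2}$, which dominates $\sup_t\|G(t)\|$. The wave is {\bf free} if $j_G=0$ and $\nabla\cdot E_G=0$. The following a priori estimate is the main point of the paper.

\begin{theorem}\label{key}
Let $U$ be an $H^1$ solution on $[0,T]$, as in Lemma \ref{local}, with $T\le1$ and $\|U_0\|\le R$. Then every wave $G$ satisfies
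\begin{equation}\label{keyest}
\int_0^T\!\!\int\big(|u|^2+K_t*|J|^2\big)|B_G|^2\,dx\,dt\le C_R\|G\|_X^2 .
\end{equation}
\end{theorem}

The wave $G$ need not be related to $U$. To see why \eqref{keyest} should hold, let $G$ be a narrow beam moving in the direction $\omega$, and write Ohm's law as
\[
J=(E+\omega\times B)+(u-\omega)\times B-\nabla\varphi .
\]
The term $(u-\omega)\times B$ produces a friction which pulls $u$ toward $\omega$, however large $B$ is. The term $E+\omega\times B$ is the part of the field that crosses the beam. It is controlled by an energy flux, so it cannot stay concentrated near the beam for long. We therefore estimate the energy of $u-\omega$ with a logarithmic weight centered on the beam.

Three difficulties arise. First, a general wave has no single direction. We use its Poynting vector in place of $\omega$, and bound the resulting quartic expression in Lemma \ref{null}. Second, the pressure is as large as the main terms. We add a second term to the weighted energy, after which the Leray projection changes the multiplier only by the square root of the weight (Lemma \ref{proj}). Third, the weighted energy of $u_0$ may be infinite. This is why the weight $K_t$ sees only lengths below $\sqrt t$. The larger lengths are handled in Lemma \ref{basic}.

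The use of a fundamental solution as a weight goes back to Maz'ya's work on higher order elliptic equations \cite{Maz}. Lemma \ref{null} combines an interaction functional of the kind used in \cite{PV} with angular decomposition and energy flux, as in \cite{KRT}. The relative energy of Section \ref{s:global} is the usual one for weak-strong uniqueness; see \cite{ASR} for this system. Two dimensions are essential in Lemmas \ref{null} and \ref{proj}.

Section \ref{s:local} contains the basic estimates and the local theory. Theorem \ref{key} is proved in Section \ref{s:pos}, and Theorem \ref{main} in Section \ref{s:global}.

\section{Local Solutions}\label{s:local}

We measure the oscillation of a function at the length $\sqrt\tau$ by
\[
m_g(\tau)=\sup_x\Big(\int\Gamma_{2\tau}(y)\,|g(x+y)-H_\tau g(x)|^4\,dy\Big)^{1/4}.
\]

\begin{lemma}\label{heat}
Whenever the right sides are finite,
\begin{gather}
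\int_0^\infty\|H_\tau g\|_\infty^2\,d\tau\le C\|g\|^2,\label{h1}\\
\int_0^\infty m_g(\tau)^2\frac{d\tau}\tau\le C\|\nabla g\|^2,\qquad
m_g(\tau)\le C\min\{\|\nabla g\|,\ \tau^{-1/4}\|g\|_4\},\label{h2}\\
\big\|H_\tau|g|^2\big\|_\infty\le C\big(\|H_tg\|_\infty+\|\nabla g\|\big)^2\Big(1+\log\frac t\tau\Big),\qquad 0<\tau\le t.\label{h3}
\end{gather}
Moreover, for $g\in W^{1,1}$,
\begin{equation}\label{h4}
\big\|k_t*|g|\big\|_\infty\le C\|\nabla g\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
The Cauchy-Schwarz inequality in the Fourier variable gives
\[
\|H_\tau g\|_\infty^2\le C\tau^{-1/2}\int|\xi|e^{-\tau|\xi|^2}|\hat g|^2\,d\xi .
\]
Integration in $\tau$ proves \eqref{h1}. Next,
\[
m_g(\tau)\le C\tau^{-1/4}\|g-H_\tau g\|_4+C\tau^{1/2}\|H_\tau\nabla g\|_\infty .
\]
Since $\dot H^{1/2}\subset L^4$, the first term is at most $C\|\theta(\tau|\xi|^2)\widehat{\nabla g}\|$ with $\theta(a)=a^{-1/4}\min(1,a)$. The function $\theta$ is bounded and lies in $L^2(da/a)$. With \eqref{h1} this proves the bounds in \eqref{h2} by $\|\nabla g\|$. The bound by $\|g\|_4$ is Young's inequality.

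For \eqref{h3} we use $H_\tau|g|^2\le|H_\tau g|^2+Cm_g(\tau)^2$ and
\[
\|H_\tau g-H_tg\|_\infty\le C\int_\tau^ta^{-1/2}\|H_{a/2}\nabla g\|_\infty\,da\le C\Big(\log\frac t\tau\Big)^{1/2}\|\nabla g\|.
\]
Finally \eqref{h4} follows from $\nabla\cdot(y/|y|)=1/|y|$ and an integration by parts.
\end{proof}

For a function of $(t,x)$ we define
\[
\|v\|_Y^2=\int_0^T\big\{\|\nabla v(t)\|^2+\|H_tv(t)\|_\infty^2\big\}\,dt .
\]
For two solutions we write $\delta U=U-\bar U$, and likewise for the other unknowns. We set
\[
Z^2=\sup_{t\le T}\|\delta U(t)\|^2+\int_0^T\big\{\|\nabla\delta u\|^2+\|\delta J\|^2\big\}\,dt .
\]

\begin{lemma}\label{basic}
Let $U,\bar U$ be Leray solutions on $[0,T]$, with $T\le1$ and with data of norm at most $R$. Then
\[
\|\delta u\|_{L^4L^4}+\|\delta n\|_{L^4L^4}+\|\delta j\|_{L^2L^2}+\|\delta u\|_Y\le C_RZ .
\]
In particular, taking $\bar U=0$, the same norms of $u$, $n$ and $j$ are at most $C_R$.
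\end{lemma}

\begin{proof}
We run the following argument first with $\bar U=0$, and then in general. The bound for $\delta u$ in $L^4L^4$ is Ladyzhenskaya's inequality.

Suppose that $g\in L^2$ and $\nabla g=a+b$. Apply Young's inequality and the Hardy-Littlewood-Sobolev inequality to \eqref{repr}. This gives, for every $\tau>0$,
\[
\|g\|_4\le C\tau^{-1/4}\|g\|+C\tau^{1/4}\|a\|+C\|b\|_{4/3}.
\]
In case (III), Ohm's law reads $\nabla\delta n=(\delta E-\delta J)+(\delta u\times B+\bar u\times\delta B)$. Optimizing in $\tau$, we obtain
\[
\|\delta n\|_4\le C\|\delta n\|^{1/2}\|\delta E-\delta J\|^{1/2}+C\|\delta u\|_4\|B\|+C\|\bar u\|_4\|\delta B\| .
\]
This bounds $\delta n$ in $L^4L^4$, and hence $\delta j=\delta J+n\,\delta u+\delta n\,\bar u$ in $L^2L^2$.

It follows that $\partial_t\delta u-\Delta\delta u={\bf P}(f+\nabla\cdot g)$ with $\|f\|_{L^2L^1}+\|g\|_{L^2L^2}\le C_RZ$. Duhamel's formula gives
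\[
H_t\delta u(t)=H_{2t}\delta u(0)+\int_0^tH_{2t-t'}{\bf P}(f+\nabla\cdot g)(t')\,dt' .
\]
Since $2t-t'\ge t$, the $L^\infty$ norm of the integral is at most $Ct^{-1}\int_0^t(\|f\|_1+\|g\|)\,dt'$. We conclude by \eqref{h1} and Hardy's inequality in $t$.
\end{proof}

\begin{lemma}\label{local}
If $U_0\in\mathcal H\cap H^1$, there are a time $T>0$, depending only on $\|U_0\|_{H^1}$, and a unique solution such that
\[
U\in C([0,T];H^1),\qquad u,n\in L^2(0,T;H^2),\qquad \partial_tU\in L^2L^2 .
\]
It satisfies \eqref{energy}. We call it an $H^1$ solution.
\end{lemma}

\begin{proof}
We iterate in this class, solving a heat equation for $u$ and Maxwell's equations for $[E,B]$. In case (III) we also solve
\[
\partial_tn-\Delta n=-\nabla\cdot(nu+E+u\times B),
\]
which is $\partial_tn=-\nabla\cdot j$ and so preserves $n=\nabla\cdot E$. By interpolation $u,n\in L^4(0,T;H^{3/2})$. We use
\[
\|ab\|_{H^1}\le C\|a\|_{H^{3/2}}\|b\|_{H^1},\qquad \|ab\|\le C\|a\|_{H^{1/2}}\|b\|_{H^{1/2}} .
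\]
These show that $j\in L^2(0,T;H^1)\cap L^4(0,T;H^{1/2})$ and that the sources of the heat equations lie in $L^4L^2$. The linear estimates require the heat sources only in $L^2L^2$, and $j$ only in $L^1(0,T;H^1)$. We thus gain a factor $T^{1/4}$, and the iteration contracts for small $T$. The regularity obtained justifies \eqref{energy}.
\end{proof}

\section{Positivity of the Weighted Energy}\label{s:pos}

The energy density and the horizontal energy flux of a field $G$ are
\[
w_G=\tfrac12|G|^2,\qquad s_G=(E_G\times B_G)^h,\qquad |s_G|\le w_G .
\]
Expanding the square shows that, for horizontal $\omega$ with $|\omega|\le1$,
\begin{equation}\label{good}
|E_G+\omega\times B_G|^2\le2(w_G-\omega\cdot s_G).
\end{equation}
Every wave obeys the first conservation law below, and a free wave also obeys the second:
\begin{equation}\label{cons}
\partial_tw_G+\nabla\cdot s_G=-j_G\cdot E_G,\qquad \partial_ts_G+\nabla\cdot\sigma_G=0 .
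\end{equation}
Here the Maxwell stress satisfies $|\sigma_G|\le Cw_G$. For two fields we define
\[
\mathcal N(G,F)=w_Gw_F-s_G\cdot s_F\ge0 .
\]
This vanishes for two plane waves moving in the same direction.

\begin{lemma}\label{null}
Let $T\le1$. Let $G$ be a free wave with data in $H^\infty$, and let $F\in C([0,T];H^1)$ be a wave. Then
\[
\int_0^T\!\!\iint K_t(x-y)\,\mathcal N\big(G(t,x),F(t,y)\big)\,dx\,dy\,dt\le C\|G(0)\|^2\|F\|_X^2 .
\]
\end{lemma}

\begin{proof}
We have $K_t(y)\le C+C\sum_{l\ge0}{\bf 1}_{|y|<2^{-l}}$, and $\mathcal N\le2w_Gw_F$. It is therefore enough to prove, for $0<r\le1$, that
\begin{equation}\label{rhalf}
\int_0^T\!\!\iint_{|x-y|<r}\mathcal N\big(G(t,x),F(t,y)\big)\,dx\,dy\,dt\le C\sqrt r\,\|G(0)\|^2\|F\|_X^2 .
\end{equation}

We first split $G$ according to its direction of travel. The field $\Psi=E_G+iB_G$ is divergence free and solves $\partial_t\Psi=-i\nabla\times\Psi$. Write $\hat\Psi=\Psi_++\Psi_-$, where $i(\xi/|\xi|)\times\Psi_\pm=\pm\Psi_\pm$. Divide the unit circle into $N\ge3$ equal arcs $\Omega_\kappa$ with midpoints $\omega_\kappa$. Let $G_\kappa$ be the real field associated with
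\[
\hat\Psi_\kappa={\bf 1}_{\xi/|\xi|\in\Omega_\kappa}\Psi_++{\bf 1}_{-\xi/|\xi|\in\Omega_\kappa}\Psi_- .
\]
The $G_\kappa$ are free waves, they are orthogonal in $L^2$, and their sum is $G$.

For horizontal $\omega$ we have $\omega\cdot s_G=\frac12\overline\Psi\cdot(i\omega\times\Psi)$, and
\[
\overline{\Psi_\pm}\cdot(i\omega\times\Psi_\pm)=\pm\,\omega\cdot\frac\xi{|\xi|}\,|\Psi_\pm|^2 .
\]
The two terms of $\hat\Psi_\kappa$ have disjoint supports. Let $w_\kappa,s_\kappa$ be the densities of $G_\kappa$. Plancherel's theorem gives, at every time,
\begin{equation}\label{sector}
\int g_\kappa\,dx\le CN^{-2}\|G_\kappa(0)\|^2,\qquad g_\kappa:=w_\kappa-\omega_\kappa\cdot s_\kappa\ge0 .
\end{equation}

Fix $\kappa$, and put $\omega=\omega_\kappa$ and $g_F=w_F-\omega\cdot s_F\ge0$. Let $h(z)=\max\{-r,\min\{z,r\}\}$. We evaluate $h$ and $h'$ at $\omega\cdot(x-y)$, the densities of $G_\kappa$ at $x$, and those of $F$ at $y$. By \eqref{cons},
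\[
\frac d{dt}\iint h\,w_\kappa w_F=\iint h'\,(w_\kappa g_F-g_\kappa w_F)-\iint h\,w_\kappa\,j_F\cdot E_F .
\]
Now $|h|\le r$ and $0\le h'\le1$, with $h'=1$ when $|x-y|<r$. Integrating in time and using \eqref{sector}, we find
\begin{equation}\label{inter}
\int_0^T\!\!\iint_{|x-y|<r}(w_\kappa g_F+g_\kappa w_F)\le C(r+N^{-2})\|G_\kappa(0)\|^2\|F\|_X^2 .
\end{equation}

If $|a|,|b|\le1=|\omega|$, then $|\omega-a|^2\le2(1-a\cdot\omega)$, and similarly for $b$. Consequently
\[
1-a\cdot b=(1-a\cdot\omega)+(1-b\cdot\omega)-(\omega-a)\cdot(\omega-b)\le2(1-a\cdot\omega)+2(1-b\cdot\omega).
\]
Hence $\mathcal N(G_\kappa,F)\le2(w_\kappa g_F+g_\kappa w_F)$. Since $\mathcal N(\cdot,F)$ is a nonnegative quadratic form, we also have $\mathcal N(G,F)\le N\sum_\kappa\mathcal N(G_\kappa,F)$. Summing \eqref{inter}, we bound the left side of \eqref{rhalf} by $C(Nr+N^{-1})\|G(0)\|^2\|F\|_X^2$. We choose $N$ comparable to $r^{-1/2}$.
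\end{proof}

For the rest of this section $U$ is as in Theorem \ref{key} and $F=[E,B]$. We fix a free wave $G$ with data in $H^\infty$ and with $\int w_G\,dx=1$, and we write $w,s,\sigma$ for $w_G,s_G,\sigma_G$. Our weights are
\[
\chi=K_t*w,\qquad\psi=K_t*s .
\]
They satisfy $|\psi|\le\chi$, $|\nabla\chi|\le k_t*w$ and $\|\chi\|_4+\|\chi\|_8\le C$. We also set
\[
\lambda(t)=1+\|\nabla u(t)\|+\|H_tu(t)\|_\infty,\qquad
\Lambda(t)=\lambda(t)+\|J(t)\|+\|u(t)\|_4^2+\|n(t)\|_4^2 .
\]
By Lemma \ref{basic},
\begin{equation}\label{Lam}
\|\Lambda\|_{L^2(0,T)}+\|F\|_X\le C_R .
\end{equation}
The multiplier for the momentum equation will be
\[
\Phi=\chi u+\int_0^tH_\tau\big(w\,H_\tau u^h\big)\,d\tau-2\psi .
\]
Here and below $u,n,\varphi,w,s$ are taken at the time $t$, and $\tau$ is only a smoothing parameter.

\begin{lemma}\label{proj}
We have ${\bf P}\Phi=\chi u-\psi+\zeta$, where $|\zeta|\le C\lambda\sqrt{1+\chi}$ pointwise.
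\end{lemma}

\begin{proof}
The third component of $\Phi$ is $\chi u_3$, so only horizontal components matter. Let ${\bf Q}={\bf I}-{\bf P}$ and ${\bf R}={\bf I}-2{\bf Q}$. For a constant horizontal vector $c$, the Hessian of the radial function $\Delta^{-1}\Gamma_\tau$ gives
\[
|{\bf R}(\Gamma_\tau c)(y)|=\frac{1-e^{-a}-ae^{-a}}{\pi|y|^2}\,|c|,\qquad a=\frac{|y|^2}{4\tau}.
\]
Therefore
\begin{equation}\label{Rker}
|{\bf R}(\Gamma_\tau c)(y)|\le C|c|\min\{|y|^{-2},\,|y|^2\tau^{-2}\}.
\end{equation}
The integral of the right side over $\tau>0$ is at most $C|c|$. Thus $2{\bf P}\psi=\psi+{\bf R}\psi$ with $|{\bf R}\psi|\le C$.

The other two horizontal terms of $\Phi$ add up to
\[
\int w(x)\int_0^t\Gamma_\tau(y-x)\{u^h(y)+c_\tau\}\,d\tau\,dx,\qquad c_\tau=H_\tau u^h(x).
\]
We fix $x$ and translate it to the origin. Then
\begin{equation}\label{split}
{\bf P}\big[\Gamma_\tau(u^h+c_\tau)\big]=\Gamma_\tau u^h-{\bf Q}\big[\Gamma_\tau(u^h-c_\tau)\big]+{\bf R}(\Gamma_\tau c_\tau).
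\end{equation}
The first term produces $\chi u^h$. By \eqref{h3},
\[
|c_\tau|\le C\lambda\Big(1+\log_+\frac t{|y|^2}+\log_+\frac{|y|^2}\tau\Big)^{1/2}.
\]
With \eqref{Rker} this gives
\[
\int_0^t|{\bf R}(\Gamma_\tau c_\tau)(y)|\,d\tau\le C\lambda\sqrt{1+K_t(y)} .
\]

Since $\nabla\cdot u=0$, the middle term of \eqref{split} is $-\nabla\Delta^{-1}g$ with $g=\nabla\Gamma_\tau\cdot(u^h-c_\tau)$. This function has mean zero. When $\tau=1$ it satisfies $\|e^{|y|^2/16}g\|_4\le Cm_u(1)$. The kernel of $\nabla\Delta^{-1}$ is $y/(2\pi|y|^2)$, which is locally in $L^{4/3}$. Using the zero mean for large $y$, we get $|\nabla\Delta^{-1}g(y)|\le Cm_u(1)(1+|y|^2)^{-1}$. By scaling, for every $\tau$,
\[
\big|{\bf Q}\big[\Gamma_\tau(u^h-c_\tau)\big](y)\big|\le\frac{C\,m_u(\tau)}{\tau+|y|^2}.
\]
By \eqref{h2}, the integral of this over $0<\tau<t$ is at most
\[
C\|\nabla u\|\Big(\int_0^t\frac{\tau\,d\tau}{(\tau+|y|^2)^2}\Big)^{1/2}\le C\lambda\sqrt{1+K_t(y)} .
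\]
We finish by integrating against the probability measure $w(x)\,dx$ and using Jensen's inequality.
\end{proof}

The next lemma deals with the potential in Ohm's law, and is not needed in case (I). Define
\begin{gather*}
V_\tau=H_\tau(n^2)-(H_\tau n)^2\ge0,\\
\Theta(y)=\int w(x)\int_0^t\Gamma_\tau(y-x)\{\varphi(y)-H_\tau\varphi(x)\}\,d\tau\,dx .
\end{gather*}

\begin{lemma}\label{pot}
We have $\|\nabla\Theta-\chi\nabla\varphi\|\le C\|\nabla\varphi\|$. In case {\rm (III)}, moreover,
\[
|(u\cdot\nabla n,\Theta)|\le C\|u\|_4\|n\|_4\|\nabla n\|,\qquad\|V_t\|_\infty\le C_R\Lambda^2 .
\]
\end{lemma}

\begin{proof}
For the first two estimates it suffices to bound the contribution of a single point $x$, which we take to be the origin. Let $g\in L^2$. Two applications of the Cauchy-Schwarz inequality and \eqref{h2} give
\begin{align*}
\int_0^t\!\!\int|g|\,|\nabla\Gamma_\tau|\,|\varphi-H_\tau\varphi(0)|\,dy\,d\tau
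&\le\int_0^tm_\varphi(\tau)\Big(\int|g|^2\frac{|\nabla\Gamma_\tau|^2}{\Gamma_{2\tau}}\,dy\Big)^{1/2}d\tau\\
&\le C\|\nabla\varphi\|\,\|g\| .
\end{align*}
Here we used that $\int_0^\infty|\nabla\Gamma_\tau(y)|^2\,\Gamma_{2\tau}(y)^{-1}\,\tau\,d\tau$ is a finite constant independent of $y\ne0$. The first estimate follows by duality.

In case (III) we integrate by parts and use H\"older's inequality:
\[
\Big|\int\Gamma_\tau\,\{n-H_\tau n(0)\}\,u\cdot\nabla n\Big|
=\frac12\Big|\int\{n-H_\tau n(0)\}^2\,u\cdot\nabla\Gamma_\tau\Big|
\le C\tau^{-3/4}\|u\|_4\,m_n(\tau)^2 .
\]
By the second part of \eqref{h2}, $\int_0^\infty\tau^{-3/4}m_n(\tau)^2\,d\tau\le C\|n\|_4\|\nabla n\|$. This proves the second estimate.

For the last one, differentiate $H_{t-\tau}(H_\tau n)^2$ in $\tau$ to get
\[
V_t=2\int_0^tH_{t-\tau}|H_\tau\nabla n|^2\,d\tau .
\]
Ohm's law gives $|\nabla n|\le|E|+|J|+|u||B|$. Hence, by \eqref{h3},
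\[
|H_\tau\nabla n|^2\le CH_\tau(|E|^2+|J|^2)+C\lambda^2\Big(1+\log\frac t\tau\Big)H_\tau|B|^2 .
\]
Therefore $V_t\le CtH_t(|E|^2+|J|^2+\lambda^2|B|^2)$, and $t\,\Gamma_t\le1$.
\end{proof}

\noindent{\it Proof of Theorem \ref{key}.} Consider the weighted energy
\[
\mathcal G(t)=\int_0^t\!\!\int\Big\{\frac w2\big(H_\tau|u|^2+|H_\tau u^h|^2+V_\tau\big)-2s\cdot H_\tau u^h\Big\}\,dx\,d\tau .
\]
The integrand is at least $w(|H_\tau u^h|^2-2|H_\tau u^h|)\ge-w$. So $\mathcal G(0)=0$ and $\mathcal G(t)\ge-t$. The function $\mathcal G$ is absolutely continuous, and
\begin{equation}\label{dG}
\frac{d\mathcal G}{dt}=I_1+I_2+(\partial_tu,\Phi)+(\partial_tn,\Theta).
\end{equation}
Here $I_1$ comes from the upper limit $\tau=t$, and $I_2$ collects the terms containing $\partial_tw$ and $\partial_ts$.

By \eqref{ohm} the force equals $J\times B+nJ+n\nabla\varphi$, and $n\nabla\varphi$ is a gradient in every case. Thus
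\[
(\partial_tu,\Phi)=(\Delta u,\Phi)+\big(J\times B+nJ-u\cdot\nabla u,\ \chi u-\psi+\zeta\big).
\]
We call a term \emph{harmless} if it is bounded above by $C_R\Lambda(\Lambda+\|\nabla\varphi\|)$. Recall that $\|\nabla n\|\le\|\nabla\varphi\|$ in every case.

\subsection*{The estimate for $I_1$ and $I_2$}
The term $I_1$ is harmless by \eqref{h3} and Lemma \ref{pot}. By \eqref{cons},
\[
I_2=\int_0^t\!\!\int\Big\{\frac s2\cdot\nabla\big(H_\tau|u|^2+|H_\tau u^h|^2+V_\tau\big)-2\sigma:\nabla H_\tau u^h\Big\}\,dx\,d\tau .
\]
For $g\in H^1$, the estimates \eqref{h4} and \eqref{h1} give at every point
\[
\int_0^t\big\{\big|\nabla H_\tau|g|^2\big|+\big|\nabla|H_\tau g|^2\big|\big\}\,d\tau\le C\|g\|\,\|\nabla g\| .
\]
Also $\int_0^t\|\nabla H_\tau u\|_\infty\,d\tau\le C\|\nabla u\|$. Since $|s|+|\sigma|\le Cw$ and $\int w=1$, the term $I_2$ is harmless.

\subsection*{The estimate for the viscous term}
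We use $2u\cdot\Delta u=\Delta|u|^2-2|\nabla u|^2$ and $\Delta H_\tau=\partial_\tau H_\tau$. This gives the identity
\[
(\Delta u,\Phi)=-\int\chi|\nabla u|^2+\Big[\int\Big\{\frac w2\big(H_\tau|u|^2+|H_\tau u^h|^2\big)-2s\cdot H_\tau u^h\Big\}\,dx\Big]_{\tau=0}^{\tau=t}.
\]
The value at $\tau=t$ is at most $C\lambda^2$ by \eqref{h3}. At $\tau=0$ we use $2s\cdot u^h\le\frac12w|u^h|^2+2w$. We obtain
\begin{equation}\label{visc}
(\Delta u,\Phi)\le-\int\chi|\nabla u|^2-\frac12\int w|u|^2+C\lambda^2 .
\end{equation}

\subsection*{The estimate for the magnetic force}
By Ohm's law, $u\times B=J-E+\nabla\varphi$. Hence
\[
(J\times B,\chi u-\psi)=-\int\chi|J|^2+\int J\cdot(\chi E+\psi\times B)-(J,\chi\nabla\varphi).
\]
We apply \eqref{good} to $F$ with $\omega=\psi/\chi$, and find
\begin{equation}\label{mag}
\int J\cdot(\chi E+\psi\times B)\le\frac14\int\chi|J|^2+2\mathcal I(t),\qquad
\mathcal I(t)=\int(\chi w_F-\psi\cdot s_F).
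\end{equation}
Notice that $\mathcal I(t)$ is exactly the double integral in Lemma \ref{null}.

The term $-(J,\chi\nabla\varphi)$ is combined with the last term of \eqref{dG}. In case (I) both vanish. In case (II) we have $n=0$ and $(J,\nabla\Theta)=0$. In case (III) we have $\partial_tn=-\nabla\cdot J-u\cdot\nabla n$. So in all cases
\[
(\partial_tn,\Theta)-(J,\chi\nabla\varphi)=(J,\nabla\Theta-\chi\nabla\varphi)-(u\cdot\nabla n,\Theta),
\]
which is harmless by Lemma \ref{pot}.

\subsection*{The estimate for the pressure correction}
By Lemma \ref{proj},
\begin{align}
\big(J\times B+nJ-u\cdot\nabla u,\ \zeta\big)
&\le C_R\lambda\big(\|\sqrt{1+\chi}\,J\|+\|\sqrt{1+\chi}\,\nabla u\|\big)\nonumber\\
&\le\frac14\int\chi|J|^2+\frac12\int\chi|\nabla u|^2+C_R\Lambda^2 .\label{press}
\end{align}

\subsection*{The estimate for the convection and the charge}
First,
\[
|(nJ-u\cdot\nabla u,\psi)|\le\|\chi\|_4\big(\|n\|_4\|J\|+\|u\|_4\|\nabla u\|\big),
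\]
which is harmless. Since $u\cdot J=u\cdot E-u\cdot\nabla\varphi$, an integration by parts gives
\[
(nJ-u\cdot\nabla u,\chi u)=\int\chi\,n\,u\cdot E+\frac12\int(n^2+|u|^2)\,u\cdot\nabla\chi .
\]
The first integral is at most $C\|\chi\|_8\|n\|_{H^1}\|u\|_4\|E\|$. By \eqref{h4}, the second is at most
\[
C\big\|\nabla\{(n^2+|u|^2)|u|\}\big\|_1\le C\big(\|n\|_4^2+\|u\|_4^2\big)\big(\|\nabla n\|+\|\nabla u\|\big).
\]
Both are harmless.

\subsection*{The closing of the estimate}
Collecting \eqref{dG}--\eqref{press} and the harmless terms, we obtain
\[
\frac{d\mathcal G}{dt}+\frac12\int\big(w|u|^2+\chi|\nabla u|^2+\chi|J|^2\big)\le2\mathcal I(t)+C_R\Lambda(\Lambda+\|\nabla\varphi\|).
\]
Let $W=|u|^2+K_t*|J|^2$. Let $A$ be the smallest constant such that
\[
\|\sqrt W\,G\|_{L^2L^2}\le A\|G(0)\|
\]
for all free waves $G$. It is finite, because $W\in L^1L^\infty$ for an $H^1$ solution. For the same reason it is enough to test with data in $H^\infty$. We integrate the differential inequality over $[0,T]$, and use $\int\chi|J|^2=\int w\,K_t*|J|^2$, Lemma \ref{null} and \eqref{Lam}. The result is
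\begin{equation}\label{A1}
A^2\le C_R\big(1+\|\nabla\varphi\|_{L^2L^2}\big).
\end{equation}

If $G$ is any wave, then $[{\bf P}E_G,B_G]$ is a wave with current ${\bf P}j_G$ and with divergence free electric field. Duhamel's formula writes it as a superposition of free waves. Minkowski's inequality then yields
\begin{equation}\label{A2}
\|\sqrt W\,B_G\|_{L^2L^2}\le A\|G\|_X .
\end{equation}
We apply this to $G=F$. Since $|\nabla\varphi|\le|E|+|J|+|u||B|$, we get
\[
\|\nabla\varphi\|_{L^2L^2}\le C_R(1+A).
\]
Now \eqref{A1} gives $A^2\le C_R(1+A)$, so that $A\le C_R$. Then \eqref{A2} is \eqref{keyest}. \qed

\section{Global Existence}\label{s:global}

We call a Leray solution {\bf regular} if it satisfies the energy equality, and if \eqref{keyest} holds on each interval of length at most one, with time measured from the start of that interval. By Theorem \ref{key}, $H^1$ solutions are regular. We first turn \eqref{keyest} into two product estimates.

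\begin{lemma}\label{prod}
Let $\bar U$ be regular on $[0,T]$, with $T\le1$ and $\|\bar U_0\|\le R$. For every wave $G$ and every $v$,
\[
\big\||\bar u||B_G|\big\|_{L^2L^2}\le C_R\|G\|_X,\qquad
\int_0^T\!\!\int|\bar J||B_G||v|\,dx\,dt\le C_R\|G\|_X\|v\|_Y .
\]
\end{lemma}

\begin{proof}
The first bound is part of \eqref{keyest}. By \eqref{repr}, $|v|\le|H_tv|+k_t*|\nabla v|$. With $g=|\bar J||B_G|$ this gives
\[
\int g|v|\le\|H_tv\|_\infty\|\bar J\|\|B_G\|+\|\nabla v\|\,\|k_t*g\| .
\]
The explicit form of $k_t$ shows that $k_t*k_t\le C(1+K_t)$. Moreover
\[
2g(x)g(y)\le|\bar J(y)|^2|B_G(x)|^2+|\bar J(x)|^2|B_G(y)|^2 .
\]
Therefore
\[
\|k_t*g\|^2\le C\|\bar J\|^2\|B_G\|^2+C\int(K_t*|\bar J|^2)\,|B_G|^2 .
\]
We integrate in time and use \eqref{keyest}.
\end{proof}

\begin{theorem}\label{stab}
For each $R$ there is $\eta\in(0,1]$ with the following property. Let $\bar U$ be a regular solution and let $U$ be any Leray solution on $[0,T]$, both with data of norm at most $R$. If $T\le\eta$ and $\int_0^T\bar{\mathcal D}\,dt\le\eta$, then
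\[
Z\le C_R\|U_0-\bar U_0\| .
\]
\end{theorem}

\begin{proof}
We claim that, in the sense of distributions in time,
\begin{equation}\label{cross}
\frac d{dt}(U,\bar U)+2(\nabla u,\nabla\bar u)+2(J,\bar J)=-\mathcal S,
\end{equation}
where $\mathcal S\in L^1(0,T)$ is given by
\begin{align*}
\mathcal S={}&(\delta J+n\,\delta u,\ \bar u\times\delta B)+(\delta u,\ \bar J\times\delta B)\\
&-(\delta u\cdot\nabla\bar u,\ \delta u)+(\delta n\,\delta u,\ \bar J)-(\delta n\,\bar u,\ \delta E).
\end{align*}

To prove this, let $\rho$ be an even mollifier and differentiate $(\rho*U,\bar U)$, using $\partial_tn=-\nabla\cdot j$ in case (III). We eliminate $E-\nabla\varphi$ from the pairing with $\bar J$, and $\bar E-\nabla\bar\varphi$ from the pairing with $J$, by Ohm's law. In case (II) the gradients can be inserted freely, because $J$ and $\bar J$ are divergence free. In case (III) we also move the derivative in $(\bar n\bar u,\nabla\rho*n)$ onto $\bar n$. If the mollifier is dropped, the result shows that the left side of \eqref{cross} equals
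\begin{align*}
&-(u\cdot\nabla u,\bar u)-(\bar u\cdot\nabla\bar u,u)\\
&+(J\times B,\bar u)+(\bar J\times\bar B,u)+(\bar J,u\times B)+(J,\bar u\times\bar B)\\
&+(nE+nu\times B,\bar u)+(\bar n\bar E+\bar n\bar u\times\bar B,u)-(\bar n\bar u,E)-(nu,\bar E)+(n\,\delta u,\nabla\bar n).
\end{align*}

We must justify the removal of $\rho$. The mollified identity is the average, against $\rho(h)\,dh$, of the same expression with $U$ replaced by $U(\cdot+h)$. By Lemmas \ref{basic} and \ref{prod}, the functions $|\bar u||B|$, $|\bar u||\bar B|$ and $\nabla\bar n$ lie in $L^2L^2$. The terms $(\bar J\times\bar B,u)$ and $(\bar J,u\times B)$ are controlled by the second bound of Lemma \ref{prod}. Every term is thus a bounded multilinear form in the norms $X$, $Y$, $L^2L^2$ and $L^4L^4$ of the components of $U$ and $J$. Translations are continuous in these norms. So each term is continuous in $h$ with values in $L^1(0,T)$, and $\rho$ can be removed.

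It remains to simplify. The first line equals $(\delta u\cdot\nabla\bar u,\delta u)$, as for the Navier-Stokes equations. The second line equals
\[
-(\delta J,\bar u\times\delta B)-(\delta u,\bar J\times\delta B).
\]
In the third line we use $(\bar n\,\delta u,\nabla\bar n)=0$ and $nB-\bar n\bar B=n\,\delta B+\delta n\,\bar B$. It becomes
\[
(\delta n\,\bar u,\delta E)-(n\,\delta u,\bar u\times\delta B)-(\delta n\,\delta u,\ \bar E+\bar u\times\bar B-\nabla\bar n).
\]
This line is present only in case (III), where the last factor is $\bar J$. We have proved \eqref{cross}.

We now add the energy inequalities of $U$ and $\bar U$ and subtract the integral of \eqref{cross}. By weak continuity we get, for every $t\le T$,
\[
\frac12\|\delta U(t)\|^2+\int_0^t\big\{\|\nabla\delta u\|^2+\|\delta J\|^2\big\}\,dt'\le\frac12Z_0^2+\int_0^T|\mathcal S|\,dt',\qquad Z_0=\|\delta U(0)\| .
\]
The field $\delta F=[\delta E,\delta B]$ is a wave with current $\delta j$. By Lemma \ref{basic},
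\[
\|\delta F\|_X\le Z_0+C_R\sqrt T\,Z .
\]
Lemmas \ref{basic} and \ref{prod} bound the time integral of the first two terms of $\mathcal S$ by $C_RZ\|\delta F\|_X$. The next two contribute at most
\[
C_R\big(\|\nabla\bar u\|_{L^2L^2}+\|\bar J\|_{L^2L^2}\big)Z^2,
\]
and the last contributes at most $C_R\sqrt T\,Z^2$. Altogether
\[
Z^2\le CZ_0^2+C_RZ_0Z+C_R\sqrt\eta\,Z^2 .
\]
Since $Z$ is finite, the theorem follows for small $\eta$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.} Let $U$ and $\bar U$ be regular solutions with data of norm at most $R$. By the energy equality, $[0,t]$ can be divided into at most $1+(t+R^2)/\eta$ intervals on which the hypotheses of Theorem \ref{stab} hold. Iterating that theorem proves \eqref{lip} for regular solutions.

Suppose that $U_0\in\mathcal H\cap H^1$. We apply \eqref{lip} to the $H^1$ solution and its translates, and find
\[
\|\nabla U(t)\|^2\le C_Re^{C_Rt}\|\nabla U_0\|^2
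\]
as long as the solution exists. By Lemma \ref{local} it is therefore global.

For general $U_0\in\mathcal H$, let $U^m$ be the global $H^1$ solutions with mollified data. These data lie in $\mathcal H$ and have norm at most $\|U_0\|$. By \eqref{lip}, on bounded time intervals $U^m$ converges in $C([0,T];L^2)$, and $\nabla u^m$ and $J^m$ converge in $L^2L^2$. By Lemma \ref{basic}, $u^m$ and $n^m$ converge in $L^4L^4$, and $j^m$ converges in $L^2L^2$. We may thus pass to the limit in every term of \eqref{nsm} and \eqref{ohm}, and in the energy equality. Fatou's lemma preserves \eqref{keyest}. The limit $\bar U$ is a global regular solution, and it lies in $C([0,\infty);\mathcal H)$.

Finally let $U$ be any Leray solution with the same data. By Theorem \ref{stab}, $U=\bar U$ on a first interval $[0,t_1]$. In particular $U$ satisfies the energy equality there, so that $U(t_1+\cdot)$ is again a Leray solution. Repeating the argument on the successive intervals of the above subdivision gives $U=\bar U$ for all times. Hence every Leray solution is regular, and \eqref{lip} holds for all of them. \qed

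\end{document}
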